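# Friedlander's isomorphism conjecture in transcendence degree one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Friedlander's isomorphism conjecture for every connected reductive group, in all degrees, over the algebraic closure of $\mathbb F_p(t)$. The main step computes the mod $\ell$ homology of a simply connected Chevalley group over any smooth affine curve over $\overline{\mathbb F}_p$, in degrees below the rank times the number of punctures. It rests on a Lefschetz theorem for non-proper moduli spaces of shtukas.

## 1. Introduction

Fix primes $\ell\ne p$ and put $k=\overline{\mathbb F}_p$. Homology and cohomology have coefficients in $\Lambda=\mathbb F_\ell$ unless stated otherwise.

Let $G$ be a connected reductive group over an algebraically closed field $K$ of characteristic different from $\ell$. Friedlander's conjecture [FM] asserts that
$$H^*_{\text{ét}}(BG)\longrightarrow H^*(G(K))\tag{1}$$
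is an isomorphism, where $G(K)$ is a discrete group. For $K=\mathbb C$ this is Milnor's conjecture [Mi] for the Lie group $G(\mathbb C)$.

### Previous results

- Friedlander and Mislin [FM], building on work of Quillen, proved the conjecture for $K=\overline{\mathbb F}_p$. Their proof uses that $G(K)$ is then a union of finite groups. Foley [Fo] extended their theorem to Kac–Moody groups.
- Over arbitrary $K$, the conjecture is known for solvable groups, for the stable general linear group (Suslin, Jardine), and for $SL_2$ in degrees at most $3$. See [Kn1].
- Homological stability then gives a range of degrees for $GL_n$. The strongest stability theorem I know is due to Galatius, Kupers and Randal-Williams [GKRW, Theorem E]: $H_d(GL_n(K),GL_{n-1}(K))=0$ for $d<5n/3$.
- Knudson [Kn2] and Wendt [We] studied the conjecture through groups over curves.

Morel [Mo] announced a proof for certain groups, based on a weak homotopy invariance property of group homology. To my knowledge a complete proof of that property has not appeared, and later work such as [We] treats the conjecture as open. The preprint [Am] claims Milnor's conjecture; it concerns characteristic zero, and its sequel again treats the statement as a conjecture.

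Thus, as far as I know, (1) had not been established in all degrees for any nontrivial semisimple group over any field other than the fields $\overline{\mathbb F}_p$.

### New results

**Theorem A.** *Let $K$ be the algebraic closure of $\mathbb F_p(t)$. Then (1) is an isomorphism for every connected reductive group $G$ over $K$ and every prime $\ell\neq p$.*

For example, $H^*(GL_n(K))=\mathbb F_\ell[c_1,\dots,c_n]$ and $H^*(SL_2(K))=\mathbb F_\ell[c_2]$.

Let $X$ be a smooth connected projective curve of genus $g$ over $k$. Let $S\subset X(k)$ be finite and nonempty, and put $U=X\setminus S$. Write $\mathbf G_U$ for the ind-algebraic group $R\mapsto G(k[U]\otimes R)$.

**Theorem B.** *Let $G$ be simply connected and almost simple of rank $r$.*

1. *The natural map $H_i(G(k[U]))\to H_i(B\mathbf G_U)$, from group homology to étale homology, is bijective for $i<r|S|$ and surjective for $i=r|S|$.*
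2. *Put $b=2g+|S|-1$. Then $H_*(B\mathbf G_U)$ is the homology of the Borel construction for the Lie group $G(\mathbb C)$ acting by conjugation on $G(\mathbb C)^b$.*

For $U=\mathbb G_m$, the group $G(k[U])$ is an affine Kac–Moody group, and Foley's theorem gives the comparison in all degrees. The range in Theorem B is the range of Harder's vanishing theorem for the rational cohomology of $S$-arithmetic groups [Ha].

**Corollary C.**

1. *For every split minimal Kac–Moody group functor $\mathcal K$, the discrete group $\mathcal K(\overline{\mathbb F_p(t)})$ has the mod $\ell$ homology of the classifying space of the topological group $\mathcal K(\mathbb C)$.*
2. *Let $\mathcal O^h$ be the henselization of a smooth curve over $k$ at a closed point, and let $G$ be semisimple and simply connected. Then $H_*(G(k))\to H_*(G(\mathcal O^h))$ is an isomorphism.*

We do not prove the conjecture in characteristic zero or in transcendence degree at least two.

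### The method

We interpolate between the discrete group and the ind-group by using shtukas with legs in $S$. Once an unbounded leg is allowed at one point, the norm argument of Friedlander and Mislin applies. Inclusion–exclusion over $S$ then reduces Theorem B to a vanishing theorem for strata of shtukas of dimension at least $(r+1)|S|$.

The idea of using Artin vanishing on such strata comes from Deligne–Lusztig varieties [DL] and Igusa varieties [CS]. Our strata have non-proper closures, and Section 3 deals with this difficulty. It uses the principle, familiar from Deligne's conjecture on the trace formula, that a high power of Frobenius dominates any fixed correspondence.

## 2. Conventions

A *prestack* is a simplicial presheaf on $k$-schemes of finite type. For such a scheme $T$, let $C_*(T)$ be the dual of $R\Gamma(T_{\text{ét}},\Lambda)$. For a prestack $\mathcal Y$, put
$$C_*(\mathcal Y)=\operatorname{hocolim}_{T\to\mathcal Y}C_*(T).$$
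We use the following standard properties (compare [GL]).

- $C_*$ commutes with homotopy colimits and satisfies the Künneth formula. In particular, the chains of a quotient $[\mathbf H\backslash\mathcal Y]$ are given by the bar construction.
- $C_*$ inverts étale-local equivalences and is $\mathbb A^1$-homotopy invariant.
- On constant prestacks, $C_*$ gives singular chains. On algebraic stacks locally of finite type, its dual is étale cohomology.
- On ind-algebraic stacks, $C_*$ ignores nilpotents and satisfies Mayer–Vietoris for finite closed covers.

There is a natural map $C_*(\mathcal Y(k))\to C_*(\mathcal Y)$. It gives the comparison maps of the introduction.

The letter $q$ runs through the sequence $p^{j!}$. Any finite amount of algebraic data is defined over $\mathbb F_q$ for large $q$. We fix such models and write $\sigma$ for the $k$-linear $q$-Frobenius endomorphism. For an open subset $M^\circ\subset M$, the sheaf $\Lambda_{M^\circ}$ is the constant sheaf extended by zero.

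We use three facts about the perverse t-structure [BBD, 2.2.5, 4.1, 4.2.4–4.2.6].

- **(P1)** $Rf_*$ is left t-exact for quasi-finite $f$, and so is $i^!$ for a closed immersion $i$.
- **(P2)** Let $\mathcal F\in{}^pD^{\ge n}(V)$. Then $H^i(V,\mathcal F)=0$ for $i<n-\dim V$. If $V$ is affine, then $H_c^i(V,\mathcal F)=0$ for $i<n$.
- **(P3)** Let $\pi$ be a $\mathbb P^1$-bundle and $\mathcal F\in{}^pD^{\ge n}$. Then $\pi^*R\pi_*\mathcal F\in{}^pD^{\ge n}$, and the counit is injective on ${}^pH^n$.

## 3. Lefschetz theorems for Frobenius-twisted correspondences

**Theorem 3.1.** *Let $Z$ and $H$ be smooth quasi-projective varieties over $k$, and let $Z_0\subset Z$ be open. Let $a:H\to Z_0$ and $c:H\to Z$ be morphisms, and let $D=D_1\cup\dots\cup D_n$ be a union of divisors in $H$. Assume:*

1. *$a$ is proper, and its restriction to $H^\circ=H\setminus D$ is affine.*
2. *Locally on $H$ there are functions $z_1,\dots,z_n$ such that $D_i=\{z_i=0\}$ and $(c,z):H\to Z\times\mathbb A^n$ is étale.*

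*Let $M=\{h\in H:c(h)=\sigma a(h)\}$. Then, for all sufficiently large $q$,*
$$H^i(M,M\cap D)=0\qquad(i<n).$$

No properness of $Z$ or $M$ is assumed.

*Proof.* Since $d\sigma=0$, the functions $z_i$ are local étale coordinates on $M$. So $M$ is smooth of dimension $n$, and $M^\circ=M\setminus D$ is dense in it. By the Mayer–Vietoris spectral sequence of a finite affine cover, we may assume that $Z_0$ is affine. Then $H^\circ$ is affine.

**Step 1: a compactification independent of $q$.** Call an affine open $V\subset H$ *good* if it carries functions $z_i$ as in (2), and $a(V)\cup c(V)$ lies in an affine open $Z_1\subset Z$. Since $Z$ is quasi-projective, finitely many good opens cover $H$.

Choose a projective compactification $\bar H$ with the following properties.

- $\bar H\setminus H$ is the support of an effective Cartier divisor $\partial$.
- Each $D_i$ extends to an effective Cartier divisor $\bar D_i$.
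- $\bar H$ has a finite cover by charts $\operatorname{Spec}R$ on which $\partial=(t)$, $\bar D_i=(h_i)$, and $V=\operatorname{Spec}R[1/t]$ is good.

These can be arranged by blow-ups that do not change $H$. For the last property, take the complements in $H$ of the good opens, and blow up the sum of the ideals of their closures. On each chart, $h_i=w_iz_i$ with $w_i\in R[1/t]^\times$.

**Step 2: a product structure near $D$.** For an integer $N$, let $M'$ be the closure of $M$ in the simultaneous blow-up of $\bar H$ along the ideals $(h_i,t^N)$. Put $u_i=h_i/t^N$. Let $D'\subset M'$ be the closed set on which some $u_i$, viewed locally as a map to $\mathbb P^1$, takes the value $0$. Let $j:M\to M'$ be the inclusion, and put $\mathcal F'=Rj_*\Lambda_{M^\circ}$.

*Claim. There is an $N$, independent of $q$, such that $\mathcal F'|_{D'}=0$.*

Work on one chart and put $A=R[1/t]$. Choose generators $x_l$ of $k[Z_1]$. Choose generators $\gamma_1,\dots,\gamma_m$ of $A$ that include generators of $R$, the element $t$, all $w_i$, and all $x_l\circ a$. Put $B=k[M^\circ\cap V]$, and let $\bar R$ be the image of $R$ in $B$.

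Let $\theta:B\to B[[\epsilon]]$ be a $k$-algebra map that is the identity modulo $\epsilon$. Write $\delta(y)=\theta(y)-y$ and $\delta_j=\delta(\gamma_j)$. The forms $d(x_l\circ c)$ and $dz_i$ generate $\Omega^1_A$. Taylor expansion, applied to these functions and to the relations among the $\gamma_j$, therefore gives identities
$$\delta_j=\sum_l\alpha_{jl}\,\delta(x_l\circ c)+\sum_i\beta_{ji}\,\delta(z_i)+Q_j(\delta_1,\dots,\delta_m).\tag{2}$$
Here $\alpha_{jl},\beta_{ji}\in A$, and $Q_j$ is a polynomial over $A$ whose terms have degree at least $2$. These data depend on neither $\theta$ nor $q$.

Choose $e\ge1$ so that, on every chart, $t^e$ multiplies all these coefficients and all $w_i^{-1}$ into $R$. Put $N=3e$.

Fix $i$. Since $z$ is étale on $M$, there is a unique $\theta$ with
$$\theta(z_i)=z_i+t^Nw_i^{-1}\epsilon,\qquad \theta(z_{i'})=z_{i'}\quad(i'\ne i).$$
On $M$ we have $x_l\circ c=(x_l\circ a)^q$. Hence $\delta(x_l\circ c)=\delta_{j(l)}^q$, where $\gamma_{j(l)}=x_l\circ a$. Substituting $\delta_j=t^e\delta_j'$ in (2) gives
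$$\delta'_j=\sum_l t^{(q-1)e}\alpha_{jl}(\delta'_{j(l)})^q+t^{2e}\beta_{ji}w_i^{-1}\epsilon+t^{-e}Q_j(t^e\delta').$$
All coefficients now lie in $R$, and the right side has no term linear in $\delta'$. Induction on the order in $\epsilon$ shows that $\delta_j'\in\epsilon\bar R[[\epsilon]]$.

It follows that $\theta(\bar R)\subset\bar R[[\epsilon]]$. Write $\sim$ for equality up to a factor in $1+\epsilon\bar R[[\epsilon]]$. Then $\theta(t)\sim t$, and $\theta(w_{i'})\sim w_{i'}$ for all $i'$. Therefore
$$\theta(u_i)\sim u_i+\epsilon,\qquad \theta(h_{i'})\sim h_{i'},\quad\theta(u_{i'})\sim u_{i'}\quad(i'\ne i).$$

A point of $M'$ with $u_i=0$ lies in a chart with coordinate ring $R'\subset B$. This ring is generated over $\bar R$ by $u_i$ and by one of $u_{i'},u_{i'}^{-1}$ for each $i'\neq i$. The displayed formulas show that $\theta(R')\subset R'[[\epsilon]]$.

The composite $R'\to(R'/u_i)[[\epsilon]]$ sends $u_i$ to a unit times $\epsilon$, and it is the quotient map modulo $\epsilon$. Thus each composite
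$$R'/u_i\twoheadrightarrow (u_i^s)/(u_i^{s+1})\to (\epsilon^s)/(\epsilon^{s+1})$$
is bijective. So the $u_i$-adic completion of $R'$ is isomorphic to $(R'/u_i)[[\epsilon]]$. Up to units, this isomorphism takes $u_i$ to $\epsilon$, and takes $t$ and the $h_{i'}$ with $i'\ne i$ to their classes in $R'/u_i$.

On this chart, $M=\{t\ne0\}$ and $M^\circ=\{t\,u_i\prod_{i'\ne i}h_{i'}\ne0\}$. Formally along $u_i=0$, the triple $(M',M,M^\circ)$ is therefore the product of another triple with $(\mathbb A^1,\mathbb A^1,\mathbb G_m)$.

Completion maps of finitely generated $k$-algebras are regular. By Popescu's theorem and smooth base change, $Rj_*$ commutes with them. On the product, the Künneth formula identifies the direct image with a complex of the form $\mathcal G\boxtimes\Lambda_{\mathbb G_m}$. This vanishes along $\epsilon=0$, which proves the claim.

**Step 3: a quasi-finite map with poles only on $D'$.** Consider an arc $\xi\in H^\circ(k((\tau)))$, and write $v$ for the valuation of a function along $\xi$. Let $\rho$ and $\kappa$ be the intersection multiplicities of the extended arc in $\bar H$ with $\partial$ and with $\sum\bar D_i$. Every fixed function $y\in k[H^\circ]$ satisfies
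$$v(y)\ge -C(\rho+\kappa),\tag{3}$$
with $C$ independent of $\xi$.

Choose generators $\psi_j$ of $k[Z_0]$ and $\varphi_j$ of $k[H^\circ]$, with $1$ in both lists. There is $\eta>0$, independent of $\xi$, such that
$$\min_j v(\psi_j\circ a)\le-\eta\rho,\qquad \min_jv(\varphi_j)\le-\eta(\rho+\kappa).\tag{4}$$
Indeed, $(\psi_j\circ a)$ is a proper map from $H$ to an affine space. Extend it to a map from a blow-up of $\bar H$ to projective space. The pullback of the hyperplane at infinity has the same support as the pullback of $\partial$, so a multiple of the former dominates the latter. The second inequality is proved in the same way, using $H^\circ$.

Choose finitely many $g_l\in k[H^\circ]$ whose common zero set is $H^\circ\setminus c^{-1}(Z_0)$. After replacing them by powers, we may assume that every $g_l\cdot(\psi_j\circ c)$ extends to a regular function on $H^\circ$.

On a finite affine cover of $c^{-1}(Z_0)$, we can write $1=\sum y_lg_l$, where the $y_l$ have poles only along $D$. So there is $C_0$ such that $\min_l v(g_l)\le C_0\kappa$ whenever $\xi$ specializes to a point of $c^{-1}(Z_0)$. Fix a positive integer $\mu>C_0/\eta$ and define
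$$f=(g_l\varphi_j^\mu)_{l,j}:H^\circ\to\mathbb A^\nu .$$
All these choices are independent of $q$. The map $f$ is quasi-finite wherever some $g_l$ is nonzero, and hence on $M^\circ$. For $\xi\in M^\circ(k((\tau)))$ it has two properties.

*(a) If $\xi$ specializes to a point of $M\cap D$, then $f(\xi)$ has a pole.* Here $\kappa>0$, and some coordinate has valuation at most $(C_0-\mu\eta)\kappa<0$.

*(b) For large $q$, if $\xi$ specializes to a point of $M'\setminus D'$, then $f(\xi)$ has no pole.* Here $v(u_i)\le0$ for all $i$, so $\kappa\le nN\rho$. By (3), each of our finitely many regular functions on $H^\circ$ has valuation at least $-C_1\rho$, with $C_1$ independent of $q$. Choose $j$ with $v(\psi_j\circ a)\le-\eta\rho$. Since $\psi_j\circ c=(\psi_j\circ a)^q$ on $M$,
$$v(g_l)=v\big(g_l\cdot(\psi_j\circ c)\big)-q\,v(\psi_j\circ a)\ge(q\eta-C_1)\rho .$$
So every coordinate of $f$ has valuation at least $(q\eta-(\mu+1)C_1)\rho$. This is nonnegative for large $q$.

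**Step 4: Artin vanishing.** Let $M''\subset M'\times\mathbb P^\nu$ be the closure of the graph of $f|_{M^\circ}$, with projection $\pi$ to $M'$. Let $E\subset M''$ be the preimage of the hyperplane at infinity. Every closed point of $M''$ is the specialization of an arc in $M^\circ$. So (a) and (b) give
$$\pi^{-1}(M)\setminus E=M^\circ,\qquad E\subset\pi^{-1}(D').$$

Let $\mathcal F''$ be the derived direct image of $\Lambda_{M^\circ}$ under $\pi^{-1}(M)\to M''$. Then $R\pi_*\mathcal F''=\mathcal F'$, so $H^i(M'',\mathcal F'')=H^i(M,M\cap D)$.

By Step 2 and proper base change, $R\Gamma(\pi^{-1}D',\mathcal F'')=0$. Hence the restriction from $H^i(M'',\mathcal F'')$ to $H^i(E,\mathcal F'')$ is zero. It follows that $H^i(M,M\cap D)$ is a quotient of
$$H^i_c(M''\setminus E,\mathcal F'')=H^i_c\big(\mathbb A^\nu,R(f|_{M^\circ})_*\Lambda\big).$$
This group vanishes for $i<n$, by (P1) and (P2). ∎

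We will apply the theorem to spaces of galleries. Let $\mathcal Z$ be a smooth algebraic stack of pure dimension $d$, with $\mathbb P^1$-bundles $\pi_i:\mathcal Z\to\mathcal Z_i$ for $1\le i\le n$. Let $Z_0\subset\mathcal Z$ be an open substack that is a quasi-projective scheme. Put
$$H=Z_0\times_{\mathcal Z_1}\mathcal Z\times_{\mathcal Z_2}\cdots\times_{\mathcal Z_n}\mathcal Z.$$
Write its points as $(y_0,\dots,y_n)$. Put $a=y_0$, $c=y_n$ and $D_i=\{y_{i-1}=y_i\}$.

Viewed from either end, the space of all galleries is a tower of $\mathbb P^1$-bundles, and the $D_i$ are pulled back from sections. So conditions (1) and (2) of Theorem 3.1 hold. The following weaker bound has the advantage of holding for all $q$ at once.

**Lemma 3.2.** *For a gallery space as above, and any $q$ such that $Z_0$ is defined over $\mathbb F_q$, we have $H^i(M,M\cap D)=0$ for $i<n-2d$.*

*Proof.* Let $H_j$ be the space of galleries $(y_0,\dots,y_j)$. Let $\mathcal K_j$ be the derived direct image of $\Lambda_{H_j^\circ}$ under $(y_0,y_j):H_j\to Z_0\times\mathcal Z$. For $j=0$ this map is an immersion, so $\mathcal K_0\in{}^pD^{\ge d}$.

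Put $\pi=1\times\pi_{j+1}$. Restriction to the section $y_{j+1}=y_j$, together with smooth base change, gives a distinguished triangle
$$\mathcal K_{j+1}\to\pi^*R\pi_*\mathcal K_j\to\mathcal K_j,$$
whose second map is the counit. By (P3) and induction, $\mathcal K_n\in{}^pD^{\ge d+n}$.

Let $\gamma:Z_0\to Z_0\times Z_0$ be the graph of $\sigma$. Its preimage $M$ has codimension $d$ in $H$ and is transverse to all intersections of the $D_i$. Base change and purity give
$$H^i(M,M\cap D)\cong H^{i+2d}(Z_0,\gamma^!\mathcal K_n).$$
By (P1) and (P2), the right side vanishes for $i+2d<n$. ∎

## 4. Proof of Theorem B(1)

Write $\mathbf G=\mathbf G_U$ and $\Gamma=G(k[U])$.

### 4.1. Parahoric bundles

Let $W$ be the affine Weyl group, and let $\Delta$ be its set of $r+1$ simple reflections. For $w\in W^S$, write $|w|$ for its length.

A *type* is a tuple $J=(J_v)_{v\in S}$ of subsets of $\Delta$. It is *proper* if $J_v\ne\Delta$ for all $v$. Let $W_J\subset W^S$ be the corresponding subgroup. Let $Fl_J$ be the product over $S$ of the corresponding partial affine flag varieties; a factor with $J_v=\Delta$ is a point. Put
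$$Fl=Fl_\emptyset,\qquad Y_J=[\mathbf G\backslash Fl_J],\qquad Y=Y_\emptyset .$$

We use the uniformization theorem of Drinfeld and Simpson [DS] for simply connected $G$:

> **(U)** For any $v\in X(k)$, a $G$-bundle on $X\times T$ becomes trivial on $(X\setminus v)\times T$ étale-locally on $T$.

For proper $J$, it follows that $Y_J$ is the moduli stack of parahoric bundles of type $J$ on $X$. This is a smooth connected algebraic stack, locally of finite type [He].

**Lemma 4.1.** *Taking homotopy colimits over proper types, we have*
$$\operatorname{hocolim}_JY_J(k)\simeq B\Gamma,\qquad \operatorname{hocolim}_JC_*(Y_J)\simeq C_*(B\mathbf G),$$
*compatibly with the comparison maps.*

*Proof.* The space $\operatorname{hocolim}_JFl_J(k)$ is a product of Bruhat–Tits buildings, so it is contractible. This gives the first equivalence.

For the second, it suffices to show that $\operatorname{hocolim}_JFl_J$ is acyclic. This is well known from the theory of topological Tits buildings, and we recall the argument. By Künneth we may assume $|S|=1$.

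The Schubert bases split the diagram $J\mapsto H_*(Fl_J)$ into summands indexed by $w\in W$. Let $R_w$ be the right descent set of $w$. The summand for $w$ is $\Lambda$ when $J\cap R_w=\emptyset$, and $0$ otherwise.

For $w\ne1$, the set $R_w$ is nonempty and proper. The poset of proper $J$ meeting $R_w$ is then contractible, by the inclusions $J\supset J\cap R_w\subset R_w$. So this summand has zero homotopy colimit. The summand for $w=1$ contributes $\Lambda$ in degree $0$. ∎

**Lemma 4.2.** *Suppose $J$ is not proper. Let $\mathbf H\subset\mathbf G$ be the stabilizer of the base point of $Fl_J$. Then $\mathbf G\to Fl_J$ is an $\mathbf H$-torsor for the étale topology, and $\mathbf H$ is connected.*

*Proof.* Say $J_v=\Delta$. A family of points of $Fl_J$ lifts locally to the product of the full affine flag varieties at the points of $S\setminus v$. By (U), applied at $v$, an element of $\mathbf G$ moves it locally into the product of the finite flag varieties. Locally, such a family is obtained from the base point by products of root elements. These lift to root elements over $X\setminus v$ by the Chinese remainder theorem. This proves the first assertion.

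For connectedness we use an argument of Drinfeld. Let $h\in\mathbf H(k)$. Root elements generate $G(k(X))$, so $h$ is a product of root elements over some smaller open $U'\subset U$. Scaling their parameters gives a path $\mathbb A^1\to\mathbf G_{U'}$ from $1$ to $h$.

Extend $J$ to a type $J'$ for $U'$ by using the affine Grassmannian at the new punctures. By the first assertion, $\mathbf G_{U'}\to Fl_{J'}$ is an $\mathbf H$-torsor.

Schubert varieties are normal [Fa] and are resolved by towers of $\mathbb P^1$-bundles, so they are simply connected. The induced $\pi_0(\mathbf H)$-torsor on $Fl_{J'}$ is therefore trivial. This gives a locally constant $\mathbf H$-equivariant map $\mathbf G_{U'}\to\pi_0(\mathbf H)$. It takes the same value at $1$ and $h$, so $h$ lies in the identity component. ∎

### 4.2. Shtukas

Define
$$\mathrm{Sht}^q=[\mathbf G\backslash(\mathbf G\times Fl)],\qquad g\cdot(b,x)=(gb\,\sigma(g)^{-1},gx).$$
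The second coordinate gives a map $\mathrm{Sht}^q\to Y$. The relative position of $x$ and $b\sigma(x)$ is an element of $W^S$. Bounding it in the Bruhat order defines closed substacks $\mathrm{Sht}^q_{\le w}$ and $\mathrm{Sht}^q_{<w}$.

For a type $J$, let $\mathrm{Sht}^q_J$ be the closed locus where $x$ and $b\sigma(x)$ have the same image in $Fl_J$. Equivalently, their relative position lies in $W_J$.

The norm $N_m(b)=b\,\sigma(b)\cdots\sigma^{m-1}(b)$ defines transition maps
$$\mathrm{Sht}^q\to\mathrm{Sht}^{q^m},\qquad(b,x)\mapsto(N_m(b),x).$$
They commute with the maps to $Y$ and preserve every $\mathrm{Sht}_J$.

Suppose $J$ is proper. The stack of fixed points of $\sigma$ on $Y_J$ is étale over $k$, because $d\sigma=0$. By Galois descent it is the discrete groupoid $Y_J(\mathbb F_q)$. Hence
$$\operatorname{colim}_q\mathrm{Sht}^q_J=Y_J(k)\times_{Y_J}Y\qquad(J\text{ proper}).\tag{5}$$

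**Lemma 4.3.** *If $J$ is not proper, then $\operatorname{colim}_qC_*(\mathrm{Sht}^q_J)\to C_*(Y)$ is a quasi-isomorphism.*

*Proof.* Let $F$ be the fibre of $Fl\to Fl_J$ over the base point. By Lemma 4.2,
$$Y=[\mathbf H\backslash F],\qquad\mathrm{Sht}^q_J=[\mathbf H\backslash(\mathbf H\times F)].$$
By the bar construction, it suffices to show that the norm maps eventually kill every class of positive degree in $H_*(\mathbf H)$.

Such a class comes from a closed subscheme $V\subset\mathbf H$ of finite type, defined over $\mathbb F_q$. Frobenius acts bijectively on the finite group $H_*(V)$, so some $\sigma^m$ acts trivially. In the convolution algebra $\operatorname{Hom}(H_*(V),H_*(\mathbf H))$ we then have
$$(N_{mm'})_*=\big((N_m)_*\big)^{m'}.$$
Since $\mathbf H$ is connected, $(N_m)_*=1+y$, where $y$ vanishes in degree $0$. The power $y^j$ vanishes in degrees below $j$. So $(1+y)^{\ell^e}=1+y^{\ell^e}=1$ for large $e$. The unit of the convolution algebra is zero in positive degrees. ∎

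**Proposition 4.4.** *Let $Y_0\subset Y$ be a quasi-compact open substack, and let $n\ge0$. For all sufficiently large $q$, and all $w\in W^S$ with $|w|\ge n$,*
$$H_i\big(\mathrm{Sht}^q_{\le w}|_{Y_0},\ \mathrm{Sht}^q_{<w}|_{Y_0}\big)=0\qquad(i<n).$$

*Proof.* Choose a reduced word for $w$. Each simple reflection $s$ gives a $\mathbb P^1$-bundle $Y\to Y_{\{s\}}$. Form the stack $M$ of galleries of this type with $y_0\in Y_0$ and $y_{|w|}=\sigma y_0$, together with its divisor $D$.

The Bott–Samelson map $M\to\mathrm{Sht}^q_{\le w}|_{Y_0}$ is proper. It is an isomorphism over the open stratum, and $D$ is the preimage of the complement. So it suffices to show that $H^i(M,D)=0$ for $i<n$.

Fix $x_0\in U(k)$, and let $Y^{(m)}\to Y$ add a trivialization along the divisor $mx_0$. This is a torsor under a connected algebraic group, compatible with all the $\mathbb P^1$-bundles. By Lang's theorem, replacing $Y$ with $Y^{(m)}$ replaces $M$ with a finite étale Galois cover. By the Hochschild–Serre spectral sequence, it suffices to prove the vanishing on one such cover, which may depend on $w$.

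The preimage in $Y^{(m)}$ of any quasi-compact open substack of $Y$ is a smooth quasi-projective scheme for large $m$. This is [Va, Lemma 3.1(a)] for $\mathrm{Bun}_G$, and $Y\to\mathrm{Bun}_G$ is smooth and projective.

Fix such an $m$ for $Y_0$, and put $d=\dim Y^{(m)}$. Lemma 3.2 handles all $w$ with $|w|\ge n+2d$ at once.

Only finitely many $w$ remain. Choose a quasi-compact open $Y_1\subset Y$ containing $Y_0$ and the endpoints of all galleries of these types that start in $Y_0$. Increase $m$ until the preimage $Z$ of $Y_1$ is quasi-projective. Now apply Theorem 3.1, with $Z_0$ the preimage of $Y_0$. ∎

### 4.3. Inclusion–exclusion

For a proper type $I$, let $\mathcal P_I$ be the poset of proper types containing $I$. Put $d(I)=\sum_{v\in S}(r-|I_v|)$, and define
$$\mathcal E_I=\operatorname*{hocolim}_{J\in\mathcal P_I}\operatorname{cone}\big(C_*(Y_J(k))\to C_*(Y_J)\big),$$
$$\Phi_I=\operatorname*{hocolim}_{J\in\mathcal P_I}\operatorname{cone}\big(C_*(Y_J(k)\times_{Y_J}Y)\to C_*(Y)\big).$$

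**Lemma 4.5.** *$H_i(\Phi_I)=0$ for $i\le d(I)$.*

*Proof.* For $v\in S$, let $\Sigma_v\subset W$ be the union of the groups $W_{J_v}$ with $I_v\subset J_v\subsetneq\Delta$. Let $A_v\subset\mathrm{Sht}^q$ be the closed locus where the relative position at $v$ lies in $\Sigma_v$. For $S'\subset S$ put $A_{S'}=\bigcap_{v\in S'}A_v$, with $A_\emptyset=\mathrm{Sht}^q$. For any union $A$ of these loci, put
$$R(A)=\operatorname{colim}_q\operatorname{cone}\big(C_*(A)\to C_*(Y)\big).$$

The locus $A_{S'}$ is the union of the $\mathrm{Sht}_J$ such that $I_v\subset J_v\subsetneq\Delta$ for $v\in S'$ and $J_v=\Delta$ for $v\notin S'$. This poset of types has a least element, and $\mathrm{Sht}_J\cap\mathrm{Sht}_{J'}=\mathrm{Sht}_{J\cap J'}$. So Mayer–Vietoris, (5) and Lemma 4.3 give
$$R(A_S)\simeq\Phi_I,\qquad R(A_{S'})\simeq0\quad(S'\ne S).$$
A second application of Mayer–Vietoris gives
$$\Phi_I[|S|-1]\simeq R\Big(\bigcup_vA_v\Big)\simeq\operatorname{colim}_qC_*\Big(\mathrm{Sht}^q,\bigcup_vA_v\Big).\tag{6}$$

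If $w_v\notin\Sigma_v$, then $I_v\cup\operatorname{supp}(w_v)=\Delta$, so $|w_v|\ge r+1-|I_v|$. Every stratum outside $\bigcup_vA_v$ therefore has $|w|\ge d(I)+|S|$.

Restrict to a quasi-compact open $Y_0\subset Y$, and attach these strata one at a time in order of length. By Proposition 4.4, the relative homology over $Y_0$ vanishes in degrees below $d(I)+|S|$ for all large $q$. The transition maps are maps over $Y$. We may therefore take the colimit first over $q$ and then over $Y_0$.

Thus (6) has no homology in degrees below $d(I)+|S|$. This is the assertion. ∎

**Lemma 4.6.** *$H_i(\mathcal E_I)=0$ for $i\le d(I)$.*

*Proof.* We work with the dual cohomology groups. For proper $J$, the map $Y\to Y_J$ is a bundle with connected structure group. Its fibre is the flag variety of a reductive group with Weyl group $W_J$. So the higher direct images of $\Lambda$ are constant. They have Schubert bases indexed by $W_J$, compatibly with inclusions of types.

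The basis element $w$ occurs exactly for the types $J\in\mathcal P_{I\cup\operatorname{supp}w}$, which form an upward closed subset of $\mathcal P_I$. Consider the Leray spectral sequence of the map of diagrams $\{Y\to Y_J\}_{J\in\mathcal P_I}$, taken relative to $\{Y_J(k)\}$. It reads
$$E_2^{i,j}=\bigoplus_{\substack{2|w|=j\\ I\cup\operatorname{supp}w\ \text{proper}}}H^i(\mathcal E_{I\cup\operatorname{supp}w})\ \Longrightarrow\ H^{i+j}(\Phi_I).$$

We argue by induction on $i$, for all $I$ at once. Let $i\le d(I)$. A differential into $E_2^{i,0}=H^i(\mathcal E_I)$, on any page, comes from a subquotient of a sum of groups $H^{i-2|w|-1}(\mathcal E_{I\cup\operatorname{supp}w})$. These vanish by induction, because
$$i-2|w|-1\le d(I)-|w|\le d(I\cup\operatorname{supp}w).$$
So $H^i(\mathcal E_I)$ injects into $H^i(\Phi_I)$, which is zero by Lemma 4.5. ∎

By Lemma 4.1, $\mathcal E_\emptyset$ is the cone of $C_*(B\Gamma)\to C_*(B\mathbf G)$. Since $d(\emptyset)=r|S|$, Theorem B(1) follows. ∎

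## 5. The étale homology of the ind-group

We keep $G$ simply connected and almost simple.

### 5.1. Comparison with characteristic zero

Let $O$ be the Witt ring of $k$, and let $\bar O$ be its integral closure in an algebraic closure of its fraction field. Fix an embedding $\bar O\subset\mathbb C$. Call a geometric object $\mathcal Y$ over $O$ *cohomologically constant* if both restriction maps
$$H^*(\mathcal Y_k)\leftarrow H^*(\mathcal Y_{\bar O})\to H^*(\mathcal Y_{\mathbb C})$$
are isomorphisms. For a smooth stack the second map is always an isomorphism, by smooth base change.

**Lemma 5.1.** *Let $\mathcal X$ be a smooth projective lift of $X$ to $O$. Then $\mathrm{Bun}_G(\mathcal X)$ is cohomologically constant.*

*Proof.* We use the acyclicity of spaces of rational maps, due to Gaitsgory [Ga] and Gaitsgory–Lurie [GL]. We include a proof with our coefficients.

Work first over $k$ or over $\mathbb C$. For a variety $V$, let $\mathcal R(V)(T)$ be the set of maps to $V$ defined on a fibrewise dense open subset of $X\times T$, up to shrinking that subset. Locally on $T$, every such subset contains the complement of a relative effective divisor.

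Suppose $V\subset\mathbb A^m$ is open and nonempty. Choose a nonzero polynomial $P$ vanishing outside $V$. Let $\mathcal Q\subset\mathcal R(V)$ be a subpresheaf generated by finitely many sections.

Fix a point $x\in X$. The rational maps occurring in $\mathcal Q$ have poles at $x$ of order less than some positive integer $n_0$. Choose a rational map $f_0:X\dashrightarrow\mathbb A^m$ whose $i$-th coordinate has a pole of order $n_0(1+\deg P)^{i-1}$ at $x$.

For $f$ in $\mathcal Q$ and $\lambda\ne0$, the distinct monomials of $P$ have distinct pole orders on $(1-\lambda)f+\lambda f_0$. So this map generically lands in $V$. The inclusion $\mathcal Q\to\mathcal R(V)$ is therefore $\mathbb A^1$-homotopic to a constant map. Since $\mathcal R(V)$ is the filtered union of such $\mathcal Q$, it is acyclic.

Finitely many translates $V_i$ of the big cell cover $G$, and the $\mathcal R(V_i)$ cover $\mathcal R(G)$ Zariski-locally. Every intersection of the $V_i$ is isomorphic to a nonempty open subset of affine space. Hence $\mathcal R(G)$ is acyclic.

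Let $\mathcal B$ classify $G$-bundles with a trivialization on a fibrewise dense open subset. By (U), $\mathcal B\to\mathrm{Bun}_G$ is an $\mathcal R(G)$-torsor. It is therefore a homology equivalence.

Now work over $O$. Let $\mathrm{Div}=\coprod_d\mathcal X^{(d)}$ be the monoid of effective divisors. Let $\mathrm{Gr}_{\mathrm{Div}}$ be the Beilinson–Drinfeld Grassmannian, which classifies a divisor, a bundle, and a trivialization away from the divisor. The monoid acts by enlarging the divisor. Form the bar construction
$$\mathcal N_\bullet=\mathrm{Gr}_{\mathrm{Div}}\times\mathrm{Div}^\bullet.$$
The divisors outside which a given trivialization is defined form a filtered poset, which is locally nonempty. So over $k$ and over $\mathbb C$, the map $\mathcal N_\bullet\to\mathcal B$ is a local equivalence. Thus $\mathcal N_\bullet\to\mathrm{Bun}_G$ is a homology equivalence on both fibres.

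Each $\mathrm{Gr}_{\mathcal X^{(d)}}$ is an increasing union of proper $O$-schemes. Stratify them by the multiplicities of the divisor and by the Cartan type of the modification at each point of its support. Up to a universal homeomorphism and a free quotient by a finite group, each stratum is an iterated affine-space bundle over a product of partial flag varieties and an ordered configuration space of $\mathcal X$.

The compactly supported direct images of $\Lambda$ from these strata to $\operatorname{Spec}O$ are constant. For configuration spaces this follows by inclusion–exclusion over the diagonals. By proper base change, $\mathcal N_\bullet$ is cohomologically constant. Since $\mathrm{Bun}_G(\mathcal X)$ is smooth, it is cohomologically constant as well. ∎

Over $\mathbb C$ we use two standard homotopy equivalences [AB], [Te]. For a smooth projective curve $X$ and a smooth affine curve $U$, the natural maps
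$$\mathrm{Bun}_G(X)^{\mathrm{top}}\to\operatorname{Map}(X(\mathbb C),BG(\mathbb C)),\qquad \mathbf G_U^{\mathrm{top}}\to\operatorname{Map}(U(\mathbb C),G(\mathbb C))\tag{7}$$
are weak equivalences.

*Proof of Theorem B(2).* Lift $(X,S)$ to $O$. The maps $Y\to\mathrm{Bun}_G$ and $Y\to Y_J$ are flag bundles with constant higher direct images. By Lemma 5.1 and the Leray spectral sequence, $Y$ is cohomologically constant. By Zeeman's comparison theorem for spectral sequences, so is $Y_J$ for every proper $J$.

Lemma 4.1 also holds over $\mathbb C$. Hence $B\mathbf G_U$ has the same cohomology as its complex counterpart. The complex affine curve is homotopy equivalent to a wedge of $b$ circles. By (7), the classifying space is therefore $\operatorname{Map}(\bigvee^bS^1,BG(\mathbb C))$. This is the stated Borel construction. ∎

### 5.2. Passing to covers

Let $\mathcal U$ be one of the following two filtered systems of smooth connected affine curves:

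- all $U$ with $k[U]\subset\overline{k(t)}$;
- all connected affine étale neighbourhoods of a closed point $x$ of a smooth curve.

The colimit of the rings $k[U]$ is $\overline{k(t)}$ in the first case and $\mathcal O^h$ in the second. A transition map $U'\to U$ extends to a finite map $X'\to X$, and $S'$ contains the preimage of $S$.

**Proposition 5.2.** *The constant maps $G\to\mathbf G_U$ induce an isomorphism*
$$H_*(BG)\cong\operatorname{colim}_{U\in\mathcal U}H_*(B\mathbf G_U).$$

*Proof.* Let $\mathrm{Gr}_S$ be the product of the affine Grassmannians at the points of $S$. By (U), $\mathrm{Bun}_G(X)=[\mathbf G_U\backslash\mathrm{Gr}_S]$, compatibly with pullback.

*The colimit of the $\mathrm{Gr}_S$ is acyclic.* Choose a rational function with a simple zero at every point of $S$. For the second system, choose it to be a unit at the marked point. Adjoin an $\ell^e$-th root of this function, and remove the ramification points. The resulting map $\mathrm{Gr}_S\to\mathrm{Gr}_{S'}$ factors through a product of copies of the map $\mathrm{Gr}\to\mathrm{Gr}$ induced by $t\mapsto t^{\ell^e}$.

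This last map is defined over $O$. The affine Grassmannian is cohomologically constant, because it is ind-proper and paved by affine spaces. Over $\mathbb C$ it is equivalent to the connected loop space $\Omega G(\mathbb C)$, and our map is the $\ell^e$-th power map. By the convolution argument of Lemma 4.3, it kills reduced homology in degrees below $\ell^e$. This proves acyclicity.

The bar construction now gives
$$\operatorname{colim}H_*(\mathrm{Bun}_G(X))\cong\operatorname{colim}H_*(B\mathbf G_U).$$
The map $H_*(BG)\to H_*(\mathrm{Bun}_G(X))$ is split injective, by evaluation at a point. It remains to show that every class lands in the image of $H_*(BG)$ after pullback to some cover.

*Killing the remaining classes.* We may assume $g\ge1$. Put $X_0=X$, and let $X_{j+1}\to X_j$ be the maximal connected abelian étale cover of exponent $\ell$. This tower lifts to $O$. Write $\Sigma_j$ for the resulting Riemann surfaces. Each transition map kills $H^1(\Sigma_j;\mathbb Z/\ell)$ and $H^2(\Sigma_j;\mathbb Z/\ell)$. So for every finitely generated abelian group $A$, the group $\operatorname{colim}_j\tilde H^*(\Sigma_j;A)$ is uniquely $\ell$-divisible.

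Since $BG(\mathbb C)$ is $3$-connected, the based mapping space $F_j=\operatorname{Map}_*(\Sigma_j,BG(\mathbb C))$ is simply connected. There are natural exact sequences
$$H^2(\Sigma_j;\pi_{i+2}BG(\mathbb C))\to\pi_iF_j\to H^1(\Sigma_j;\pi_{i+1}BG(\mathbb C)).$$
They are short exact, because the suspension of a closed oriented surface is a wedge of spheres. Thus $\operatorname{hocolim}_jF_j$ is simply connected with uniquely $\ell$-divisible homotopy groups. It is therefore $\mathbb F_\ell$-acyclic.

The evaluation fibrations, (7) and Lemma 5.1 now give
$$\operatorname{colim}_jH_i(\mathrm{Bun}_G(X_j))\cong H_i(BG(\mathbb C)).$$
The right side has the same finite dimension as $H_i(BG)$, by the usual base change theorem for $BG$ (see [FM]). So the injection from $H_i(BG)$ into the left side is bijective. ∎

## 6. Proofs of Theorem A and Corollary C

First let $G$ be simply connected and almost simple. Let $R$ be $K=\overline{k(t)}$ or $\mathcal O^h$, and let $\mathcal U$ be the corresponding system of curves. Group homology commutes with filtered colimits, so we have a commutative square
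$$\begin{array}{ccc}
H_*(G(k))&\longrightarrow&H_*(G(R))=\operatorname{colim}_{\mathcal U}H_*(G(k[U]))\\
\downarrow&&\downarrow\\
H_*(BG)&\longrightarrow&\operatorname{colim}_{\mathcal U}H_*(B\mathbf G_U).
\end{array}$$
The left map is an isomorphism by Friedlander–Mislin. The bottom map is an isomorphism by Proposition 5.2. The right map is an isomorphism by Theorem B(1), because $|S|$ tends to infinity in $\mathcal U$. Hence the top map is an isomorphism. By the Künneth formula, the same holds for all simply connected semisimple groups. This proves Corollary C(2).

Now let $G$ be any connected reductive group over $K$. It is split, so it is defined over $k$. We claim that
$$H_*(G(k))\xrightarrow{\ \sim\ }H_*(G(K)).\tag{8}$$

For a torus this holds because $K^\times/k^\times$ is uniquely divisible, and hence $\mathbb F_\ell$-acyclic. In general there is a central isogeny $\tilde G\to G$, where $\tilde G$ is the product of a torus and a simply connected semisimple group. So (8) holds for $\tilde G$.

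On $k$-points and on $K$-points, the isogeny is surjective with the same finite central kernel $A$. Comparing the Serre spectral sequences of the fibrations
$$B\tilde G(F)\to BG(F)\to B^2A\qquad(F=k,K)$$
proves (8).

The composite $H^*_{\text{ét}}(BG_K)\to H^*(G(K))\to H^*(G(k))$ is an isomorphism, by Friedlander–Mislin and the invariance of étale cohomology under extension of algebraically closed fields. The second map is an isomorphism by (8). So the first map is an isomorphism, which is Theorem A.

Finally, Foley [Fo] proves two results about a Kac–Moody functor $\mathcal K$.

- For every field $F$ of characteristic $p$, the natural map $\operatorname{hocolim}_IBG_I(F)\to B\mathcal K(F)$ is a mod $\ell$ equivalence. Here the $G_I$ are the reductive Levi subgroups of finite type.
- There is a mod $\ell$ equivalence from $B\mathcal K(k)$ to the classifying space of the topological group $\mathcal K(\mathbb C)$.

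By the first result and (8), the map $B\mathcal K(k)\to B\mathcal K(K)$ is a mod $\ell$ equivalence. The second result then gives Corollary C(1). ∎
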